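\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{Q}[equation]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\br}{\mathbb R}
\newcommand{\z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\m}{\mathsf m}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\adj}{\operatorname{adj}}
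\newcommand{\tr}{\operatorname{tr}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}

\begin{document}

\title[Full limit sets and a growth dichotomy]{Full limit sets and a growth dichotomy for discrete subgroups of $\SL_3(\br)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a finitely generated Zariski dense discrete subgroup of $G=\SL_3(\br)$ whose limit set is the whole Furstenberg boundary. We show that either $\Ga$ is a lattice, or its growth indicator is at most half that of a lattice, in which case $L^2(\Ga\backslash G)$ is tempered. Thus the question of Lee and Oh on full limit sets, in the finitely generated form posed by Dey and Hurtado, has a positive answer for all non-tempered subgroups of $G$. Applications include gap theorems for the bottom of the spectrum and for the dimension of the conical limit set.
\end{abstract}

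\maketitle

\section{Introduction}
Let $G=\SL_3(\br)$. Its Furstenberg boundary $\F$ is the space of pairs $(x,\ell)$, where $x$ is a point of the projective plane $\mathbb P^2$ and $\ell$ is a line through $x$. Every lattice of $G$ acts minimally on $\F$. This paper concerns the converse. We prove that a finitely generated Zariski dense discrete subgroup acting minimally on $\F$ is a lattice as soon as it grows more than half as fast as a lattice.

\medskip

We first fix some notation. Let $\sigma_1(g)\ge\sigma_2(g)\ge\sigma_3(g)$ be the singular values of $g\in G$. The Cartan projection $\mu(g)=(\log\sigma_i(g))_i$ lies in the Weyl chamber $\fa^+=\{v_1\ge v_2\ge v_3,\ \sum v_i=0\}$, and the half sum of the positive roots is $\rho(v)=v_1-v_3$.

Let $\Ga<G$ be a Zariski dense discrete subgroup. Its limit set $\La$ is the unique $\Ga$-minimal closed subset of $\F$ \cite{Be}. Its growth indicator $\psi_\Ga$ is the homogeneous function on $\fa^+$ whose value at a unit vector $v$ is the infimum, over open cones $\mathcal C\ni v$, of the abscissa of convergence of $\sum_{\ga\in\Ga,\,\mu(\ga)\in\mathcal C}e^{-t\|\mu(\ga)\|}$. For a lattice, $\La=\F$ and $\psi_\Ga=2\rho$ \cite{Q1}.

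\subsection*{Groups with full limit set}
Lee and Oh \cite{LO} proved that limit sets of Zariski dense Anosov subgroups in higher rank are Lebesgue null. They asked whether, in a simple group of higher rank, the condition $\La=\F$ characterizes lattices. Dey and Hurtado constructed infinitely generated counterexamples, and posed the question again for finitely generated groups \cite[Question 1.1]{DH}. Our main result answers it in $\SL_3(\br)$ whenever $\psi_\Ga$ exceeds $\rho$ in some direction.

\begin{thm}\label{main}
Let $\Ga<\SL_3(\br)$ be a finitely generated Zariski dense discrete subgroup with $\La=\F$. Then either
$$\Ga\text{ is a lattice}\qquad\text{or}\qquad\psi_\Ga\le\rho .$$
\end{thm}

In concrete terms, the number of $\ga\in\Ga$ with $\|\ga\|\|\ga^{-1}\|\le T$ is $T^{2+o(1)}$ in the first case and at most $T^{1+o(1)}$ in the second.

The existence of some gap between lattices and other discrete subgroups follows from property (T), as shown by Leuzinger \cite{Le} and Quint \cite{Q2}. In the explicit form of \cite[Thm. 7.1]{LO}, it says that
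\begin{equation}\label{T}
\psi_\Ga\le\tfrac32\rho\quad\text{if $\Ga<G$ has infinite covolume}.
\end{equation}
The group $\SL_2(\z)\ltimes\z^2$ shows that \eqref{T} cannot be improved without further hypotheses. The inequality $\psi_\Ga\le\rho$ is of a different nature, being equivalent to the temperedness of $L^2(\Ga\backslash G)$ (\cite{LWW}, see also \cite{EO}). It has been studied mainly for Anosov subgroups, whose limit sets are small. Fr\k{a}czyk and Oh \cite{FO} showed that it fails for some Zariski dense non-lattices in $\SO(n,2)$. For other characterizations of lattices among discrete subgroups in higher rank, see \cite{FG} and \cite{FL}.

\subsection*{Spectrum and conical limit sets}
Let $\la_0$ be the bottom of the $L^2$-spectrum of the Laplacian on $\Ga\backslash G/\SO(3)$. Let $\La_c\subset\F$ be the conical limit set, which consists of the flags whose Weyl chambers pass within a bounded distance of infinitely many points of a $\Ga$-orbit.

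\begin{thm}[Dichotomy for full limit sets]\label{dich}
Let $\Ga$ be as in Theorem \ref{main}. The following are equivalent:
\begin{enumerate}
\item $\Ga$ is a lattice (resp. is not a lattice);
\item $\psi_\Ga=2\rho$ (resp. $\psi_\Ga\le\rho$);
\item $L^2(\Ga\backslash G)$ is not tempered (resp. is tempered);
\item $\la_0=0$ (resp. $\la_0=\|\rho\|^2$);
\item $\La_c$ has full Lebesgue measure (resp. $\dim_H\La_c\le\dim\F-1$).
\end{enumerate}
\end{thm}

\subsection*{Thin subgroups of $\SL_3(\z)$}
Dey and Hurtado gave algebraic criteria for a subgroup of $\SL_3(\z)$ to have full limit set, motivated by Kapovich's question whether $\SL_3(\z)$ contains $\z^2*\z$. Together with their criteria, Theorem \ref{main} gives the following. Finite generation is not assumed here.

\begin{cor}\label{thin}
Let $\Ga<\SL_3(\z)$ be a Zariski dense subgroup which contains $\z^2$, or an element of infinite order with a non-real eigenvalue. Then either $\Ga$ has finite index or $L^2(\Ga\backslash G)$ is tempered.
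\end{cor}

\subsection*{Folded products}
Set $\delta=\psi_\Ga(1,0,-1)$, so that $\Ga$ has about $R^\delta$ elements with singular values near $(R,1,R^{-1})$. The content of Theorem \ref{main} is that $2<\delta\le3$ is impossible. Call a pair of such elements \emph{folded} if the attracting point of the second is within $R^{-1}$ of the repelling line of the first. The product of a folded pair typically has singular values $(R,R,R^{-2})$, and $\Ga$ has at most about $R^{3\delta/2}$ elements of this size. On the other hand, one expects $R^{2\delta-1}$ folded pairs, which is too many exactly when $\delta>2$. A similar count is behind the threshold $1/2$ in Gromov's density model \cite{Gr}. The work lies in showing that folded pairs do occur at the expected rate and that their products are essentially distinct.

The first point is a lower bound for the intersection of two Cantor sets, with no parameter to perturb as in \cite{MY}. From finite generation and $\La=\F$, we obtain an element of $\Ga$ of size polynomial in $r^{-1}$ which makes the two sets overlap at a given scale $r$. The mechanism resembles the blenders of Bonatti and D\'iaz \cite{BD}. We then show that the overlap persists down to the scale $r^J$ for any fixed $J$, where the cost of that element is negligible. Both this step and the second point rest on a dimension estimate for stationary measures, for which we use the projection theorems of Li, Pan and Xu \cite{LPX} and of Orponen \cite{Or}.

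\begin{rmk}
The argument gives no information when $\psi_\Ga\le\rho$, so we do not settle the question of Dey and Hurtado in that range. It is also specific to $\SL_3(\br)$, where folding reduces the size of a product enough to give a contradiction.
\end{rmk}

\begin{Q}
Does Theorem \ref{main} hold in every simple group of higher rank? Does it hold without finite generation?
\end{Q}

\subsection*{Organization}
In section 2, we choose a free semigroup carrying almost all the growth of $\Ga$. Section 3 contains the only use of finite generation and of $\La=\F$. In section 4, we estimate the dimension of stationary measures. In section 5, we produce folded pairs. In section 6, we count their products and prove the results stated above.

\section{Preliminaries}
We use the same letter for a non-zero vector and its class in $\mathbb P^2$, and set $d(v,v')=\|v\wedge v'\|/\|v\|\|v'\|$. We regard $\wedge$ as the cross product, so that $gv\wedge gv'=g^{-t}(v\wedge v')$, where $g^{-t}$ is the inverse transpose. For $g\in G$, put
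$$N(g)=(\|g\|\|g^{-1}\|)^{1/2}=e^{\rho(\mu(g))/2},\qquad \theta(g)=\frac{\sigma_2(g)}{\sigma_1(g)}=\frac{\|g^{-1}\|}{\|g\|^2},$$
and choose a unit vector $p(g)$ with $\|g\,p(g)\|=\sigma_3(g)$. For a unit vector $v$,
\begin{equation}\label{low}
\|gv\|\ge\sigma_2(g)\,d(v,p(g))\quad\text{and}\quad\|gv\|\ge\|g\|\,|\langle v,p(g^{-t})\rangle| .
\end{equation}

In this section, $\Ga<G$ is any Zariski dense discrete subgroup and $\delta=\psi_\Ga(1,0,-1)$. The function $\psi_\Ga$ is concave and invariant under the opposition involution \cite{Q1}, and therefore $\psi_\Ga\le\frac\delta2\rho$. Hence $\psi_\Ga\le\rho$ if and only if $\delta\le2$. By \cite[Lem. III.1.3]{Q1}, for every $\e>0$,
\begin{equation}\label{count}
\#\{\ga\in\Ga:N(\ga)\le T\}\ll_\e T^{\delta+\e}\qquad(T\ge1).
\end{equation}

We will fix a small $\e>0$ and work at a large scale $R$. The notation $X\les Y$ means that $X\le R^{C\e}Y$ for all sufficiently large $R$, where $C$ is an \emph{absolute} constant. We write $X\approx Y$ if $X\les Y\les X$. Constants in $O(\e)$ are absolute as well.

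The following lemma locates the quotient of two elements which contract a common vector.

\begin{lem}\label{tri}
Let $b,b'\in G$ satisfy $\|b^{\pm1}\|\approx\|b'^{\pm1}\|\approx R$. Suppose that $\|bv\|\les R^{-1}$ and $\|b'v\|\les R^{-1}$ for some unit vector $v$. Then $\tau=b'b^{-1}$ satisfies $\|\tau^{\pm1}\|\approx N(\tau)\les R$, and
$$d(x,p(\tau))\les N(\tau)^{-1}\quad\text{for every unit vector $x$ with }\|b^{-1}x\|\les R^{-1}.$$
\end{lem}
\begin{proof}
Let $H=v^\perp$. The singular values of $b|_H$ are at most $\sigma_1(b)\approx R$ and $\sigma_2(b)\approx1$. Their product, multiplied by $\|bv\|$ and by the sine of the angle between $bv$ and $bH$, equals $1$. Hence these singular values are $\approx R$ and $\approx1$, we have $\|bv\|\approx R^{-1}$, and the sine is $\approx1$. The same holds for $b'$.

Now $\tau$ maps $bv$ to $b'v$ and $bH$ to $b'H$, the latter with determinant $\approx1$ and norm $r\les R$. So the singular values of $\tau$ are $\approx r,1,r^{-1}$. Take a unit vector $z\in bH$ with $\|\tau z\|\approx r^{-1}$. Then $\|b^{-1}z\|=\|(b'|_H)^{-1}\tau z\|\les r^{-1}$. By \eqref{low}, both $p(\tau)$ and $p(b^{-1})$ are at distance $\les r^{-1}$ from $z$, while $d(x,p(b^{-1}))\les R^{-1}$.
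\end{proof}

\subsection*{Dominant matrices}
Set $\kappa=1/100$. A non-zero matrix $X$ is \emph{$(i,\kappa)$-dominant} if every entry other than $X_{ii}$ has absolute value at most $\kappa|X_{ii}|$. Let $\sS_1$ be the semigroup generated by the $(1,\kappa)$-dominant elements of $G$. Let $\sS_3$ be the semigroup generated by the elements whose inverse is $(3,\kappa)$-dominant. Both are stable under transposition. Put
$$\sC_i=\{v\ne0:|v_j|\le2\kappa|v_i|\text{ for }j\ne i\}.$$
An induction on the number of factors shows that each $g\in\sS_1$ preserves $\sC_1$ and is $(1,2\kappa)$-dominant. Hence, with absolute constants,
\begin{equation}\label{dom}
\|gy\|\asymp\|g\|\|y\|\quad\text{and}\quad\|gg'\|\asymp\|g\|\|g'\|\qquad(g,g'\in\sS_1,\ y\in\sC_1).
\end{equation}
Since $\|gv\wedge gy\|\le\sigma_1(g)\sigma_2(g)\|v\|\|y\|$, it follows that
\begin{equation}\label{needle}
\operatorname{dist}(gv,\br gy)\ll\sigma_2(g)\|v\|\qquad(v\in\br^3).
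\end{equation}
In particular, $g\sC_1$ has diameter $O(\theta(g))$ in $\mathbb P^2$. The same statements hold for the inverses of elements of $\sS_3$ and the cone $\sC_3$.

The group $\Ga$ contains a loxodromic element \cite{Be}. After a conjugation, we assume that it contains a diagonal matrix $h$ with $|h_{11}|>|h_{22}|>|h_{33}|$. The next lemma is a variant of known constructions of large free semigroups (cf. \cite{AMS}, \cite{JLPX}, \cite{Sk}).

\begin{lem}\label{alph}
For every small $\e>0$, there exist $Q>1$ and a finite subset $\A\subset\Ga\cap\sS_1\cap\sS_3$ such that:
\begin{enumerate}
\item every product $a$ of $k$ elements of $\A$ satisfies $R^{1-\e}\le\|a^{\pm1}\|\le R^{1+\e}$, where $R=Q^k$;
\item $\#\A\ge Q^{\delta-O(\e)}$;
\item distinct words of the same length in $\A$ give distinct elements of $\Ga$;
\item $\A$ generates a Zariski dense subgroup.
\end{enumerate}
\end{lem}
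\begin{proof}
By the definition of $\psi_\Ga$, there are arbitrarily large $Q$ for which at least $Q^{\delta-\e}$ elements $\ga\in\Ga$ satisfy $Q^{1-\e/2}\le\|\ga^{\pm1}\|\le Q^{1+\e/2}$. Given non-zero matrices $X,Y$, Zariski density provides $s,s'\in\Ga$ with $(sXs')_{11}\ne0$ and $(s'^{-1}Ys^{-1})_{33}\ne0$. By compactness, there is an integer $m$ such that for every $\ga$ we have $h^ms\ga s'h^m\in\sS_1\cap\sS_3$ for some $s,s'$ in a fixed finite set. Modify our elements in this way. Among the results, let $\A$ be a maximal subset with $N(a'^{-1}a)>Q^{C\e}$ for all $a\ne a'$, where $C$ is a large absolute constant. For large $Q$, (1) follows from \eqref{dom} and (2) from \eqref{count}.

For (3), suppose that $aw=a'w'$, where $a,a'\in\A$ and $w,w'$ are possibly empty words. Lemma \ref{tri} applies at the scale $Q$ to $b=a^{-1}$ and $b'=a'^{-1}$, with $v$ parallel to $awe_1$ and $x$ parallel to $a^{-1}e_3$. Here $\tau=a'^{-1}a=w'w^{-1}$. The unit vector $n$ parallel to $w^{-t}e_3$ satisfies
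$$\|\tau^{-t}n\|\asymp\|w'^{-1}\|/\|w^{-1}\|\asymp\|a^{-1}\|/\|a'^{-1}\|\approx1,$$
so $|\langle n,p(\tau)\rangle|\les N(\tau)^{-1}$ by \eqref{low}. As $n,x\in\sC_3$, we get $1\ll|\langle n,x\rangle|\les N(\tau)^{-1}$. For large $C$, this forces $a=a'$.

To obtain (4), take distinct $a_1,a_2\in\A$. We will replace $a_2$ by $a_2t$, with $t$ in a finite subset of $\Ga\cap\sS_1\cap\sS_3$ independent of $Q$; the proofs of (1)--(3) are not affected. Choose a finite set $F\subset\{\ga\in\Ga:\ga_{11}(\ga^{-1})_{33}\ne0\}$ on which no non-zero polynomial function on $G$ of degree at most $11$ vanishes identically. For a large fixed $m$, the set $h^mFh^m$ has the same property and lies in $\sS_1\cap\sS_3$. The element $a_1$ is loxodromic, since $a_1$ contracts $\sC_1$ and $a_1^{-1}$ contracts $\sC_3$. So there is $t\in h^mFh^m$ such that $a_2t$ has no zero entry in an eigenbasis of $a_1$, and $\tr(a_2t)\ne\tr((a_2t)^{-1})$. Then $\langle a_1,a_2t\rangle$ is strongly irreducible and preserves no non-degenerate quadratic form, hence is Zariski dense.
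\end{proof}

For a word $a$ as in (1), we record that
\begin{equation}\label{gaps}
R^{-1-3\e}\le\theta(a^{\pm1})\le R^{-1+3\e}\quad\text{and}\quad\sigma_3(a)/\sigma_1(a)\le R^{-2+2\e}.
\end{equation}
Let $\sP$ be the uniform Bernoulli measure on $\Om=\A^{\mathbb N}$. A \emph{$k$-cylinder} is a subset of $\Om$ obtained by fixing the first $k$ letters. The limits in $\mathbb P^2$
\begin{gather*}
x(\om)=\lim_k\om_1\cdots\om_ke_1,\qquad f(\om)=\lim_k\om_1^t\cdots\om_k^te_1,\\
x^-(\om)=\lim_k\om_1^{-1}\cdots\om_k^{-1}e_3
\end{gather*}
exist and are continuous in $\om$. We represent $x(\om),f(\om)\in\sC_1$ by vectors with first coordinate $1$. The laws $\nu$ of $x$ and $\nu^-$ of $x^-$ are the stationary measures of the uniform measures on $\A$ and $\A^{-1}$.

\subsection*{Standing assumptions}
From now until the proof of Theorem \ref{main} is complete, we assume that
\begin{equation}\label{stand}
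\Ga\text{ is finitely generated},\qquad\La=\F,\qquad2<\delta\le3 .
\end{equation}
We fix $0<\e<1/20$, small in terms of $\delta$, and take $Q$ and $\A$ from Lemma \ref{alph}. The pair $(\Ga^t,\A^t)$ satisfies the same assumptions, with $f$ in the role of $x$. Every statement below therefore has a transposed version.

\section{Removing distortion along a plane}
Let $\mathcal L$ be the compact set of planes in $\br^3$ with normal vector in $\sC_3$. It is preserved by $\sS_3$. For an injective linear map $\iota$ from $\br^2$ to a Euclidean space, let $\dis\iota\ge1$ be the ratio of its two singular values. Our goal in this section is the following.

\begin{prop}\label{steer}
There exists $C_0\ge1$ such that for every linear map $\iota:\br^2\to\br^3$ with image in $\mathcal L$, some $w\in(\Ga\cap\sS_3)\cup\{e\}$ satisfies
$$\dis(w\iota)\le C_0\quad\text{and}\quad\|w\|\le(\dis\iota)^{C_0}.$$
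\end{prop}

Fix a finite symmetric generating set $S$ of $\Ga$, and put $C_S=\max_{s\in S}N(s)^2$. The next two lemmas both use the connectedness of the Cayley graph.

\begin{lem}\label{rank2}
There is a sequence $\ga_j\in\Ga$ such that $\ga_j/\|\ga_j\|$ converges to a matrix of rank two.
\end{lem}
\begin{proof}
Suppose not. Then $\theta(\ga)\to0$ and $\theta(\ga^{-1})\to0$ as $\ga\to\infty$. For each $\ga$, choose a Cartan decomposition $\ga=k\exp(\mu(\ga))k'$, and let $\xi_\ga=(x_\ga,\ell_\ga)$ be the image of the standard flag under $k$. These flags are dense in $\F$, because $\La=\F$. We have
\begin{equation}\label{edge}
d(x_{\ga s},x_\ga)\le C_S\theta(\ga)\qquad(s\in S),
\end{equation}
and the dual inequality holds for $\ell_\ga$ with $\theta(\ga^{-1})$.

Call a flag $(p,\la)$, with $\|p\|=1$, \emph{straight} if there is a sequence $g_k\in\Ga$ such that $g_{k+1}g_k^{-1}$ is bounded, $\theta(g_k)\to0$, and
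$$\|g_kp\|\ll\sigma_3(g_k),\qquad\|g_k|_\la\|\ll\sigma_2(g_k).$$
Taking $g_k=\om_k\cdots\om_1$, we see from \eqref{dom} and \eqref{needle} that $(x^-(\om),f(\om)^\perp)$ is a straight flag. The law of $f$ has no atoms, by strong irreducibility, and straightness is $\Ga$-invariant. By minimality, the straight flags in any non-empty open subset of $\F$ involve uncountably many lines.

Given $B\subset\F$, call a line $\la$ \emph{blocking} if the set
$$F_\la=\{\ga\in\Ga:\xi_\ga\in B,\ d(x_\ga,\la)\le C_S\theta(\ga)\}$$
is finite. We claim that $\la$ is blocking if $(p,\la)$ is straight and $p$ is bounded away from the lines of the flags in $B$. Otherwise, let $\ga\to\infty$ in $F_\la$, and choose $g=g_k$ with $\theta(g)\asymp\theta(\ga)$. Then
\begin{gather*}
\|g\ga\|\ll\sigma_2(g)\sigma_1(\ga)+\sigma_1(g)\sigma_2(\ga)\asymp(\|g^{-1}\|\|\ga^{-1}\|)^{1/2},\\
\|(g\ga)^{-1}\|\ge\|\ga^{-1}p\|/\|gp\|\gg d(p,\ell_\ga)\,\|g^{-1}\|\|\ga^{-1}\|.
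\end{gather*}
Thus $g\ga\to\infty$ and $\theta(g\ga)\gg1$, a contradiction. The same argument for $\Ga^t$ gives blocking lines in the dual plane.

Fix a flag $(x_0,\ell_0)$ and three lines through $x_0$ other than $\ell_0$, and make a similar choice in the dual plane. If $B$ is a small neighborhood of $(x_0,\ell_0)$, then every non-empty open set of lines near one of these six contains uncountably many blocking lines. So there are small open triangles $\Delta\ni x_0$ and $\Delta^*\ni\ell_0$, bounded by blocking lines, such that $\F\cap(\Delta\times\Delta^*)\subset B$ and every point of $\Delta$ lies on a line belonging to $\Delta^*$.

Uncountably many blocking lines meet $\Delta$, so infinitely many of them have the same set $F_\la$. Let $F$ be the union of this set, of $\{e\}$, and of the six finite sets attached to the sides of the triangles. Finitely many of these lines cut $\Delta$ into more than $\#F$ open convex pieces $\Delta_i$. Each of the disjoint open sets $U_i=\F\cap(\Delta_i\times\Delta^*)$ contains some $\xi_\ga$. If $\xi_\ga\in U_i$ and $\ga\notin F$, then $\xi_{\ga s}\in U_i$ for all $s\in S$, by \eqref{edge} and its dual. Following a path from $\ga$ to $e$, we find an element of $F$ whose flag lies in $U_i$. This cannot hold for every $i$.
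\end{proof}

Let $\xi=(x,\ell)$ be a flag and let $x,y$ be an orthonormal basis of $\ell$. For a matrix $g$ which is injective on $\ell$, the derivative of $g$ along $\ell$ at $x$ is
$$J_g(\xi)=\|gx\wedge gy\|/\|gx\|^2 .$$
It does not change when $g$ is multiplied by a scalar, and it satisfies the chain rule. Put $M(\xi)=\sup_{\ga\in\Ga}J_\ga(\xi)$.

\begin{lem}\label{expand}
We have $M(\xi)=\infty$ for every $\xi\in\F$.
\end{lem}
\begin{proof}
We first show that for every line $\ell$ and every $T>0$,
\begin{equation}\label{fin}
\text{only finitely many $x\in\ell$ satisfy }M(x,\ell)\le T .
\end{equation}
Identify $\mathbb H^2$ with the space of inner products of determinant one on the plane $\ell$. Its boundary is the projective line $\ell$, and the horoballs at $x$ are the sets $\{z:z(x,x)<c\}$. Let $z_\ga\in\mathbb H^2$ be proportional to $\langle\ga\,\cdot,\ga\,\cdot\rangle$, so that $z_\ga(x,x)=J_\ga(x,\ell)^{-1}$. The geodesic segments $[z_\ga,z_{s\ga}]$, for $\ga\in\Ga$ and $s\in S$, have bounded length, and their union $Z$ is connected. If $g$ is a conjugate of $h$ in $\Ga$ with repelling line $\la\ne\ell$, then $z_{g^k}\to\ell\cap\la$. These lines $\la$ are dense, so $Z$ accumulates at every boundary point.

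Each $x$ in \eqref{fin} is the base of a horoball disjoint from $Z$, whose radius in the disc model is independent of $x$. If there were infinitely many, two of them would meet. Their union would separate two boundary arcs from each other, contradicting the connectedness of $Z$. This proves \eqref{fin}.

Let $g=\lim\ga_j/\|\ga_j\|$ have rank two. Suppose that $\xi=(x,\ell)$ satisfies $M(\xi)<\infty$ and $\ker g\not\subset\ell$. Take $g'\in g\Ga$ with $\ker g'\not\subset g\ell$. Since $g'$ is a limit of multiples of elements of $\Ga$, the chain rule gives
$$M(g'\ga_j\xi)\le M(\xi)/J_{g'\ga_j}(\xi)$$
for large $j$, and the right side is bounded. All the flags $g'\ga_j\xi$ have the same line, namely the image of $g$. By \eqref{fin}, the convergent sequence $g'\ga_jx$ is eventually constant. This means that $\ga_jx$ eventually lies on the line joining $gx$ to $\ker g'$. Two choices of $g'$ giving different lines show that $\ga_jx=gx$ in $\mathbb P^2$ for all large $j$.

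If the $\Ga$-invariant set $\{M<\infty\}$ is non-empty, it is dense. The last conclusion then holds for four points $x$ in general position. So $\ga_j$ is eventually constant, which is absurd.
\end{proof}

\subsection*{Proof of Proposition \ref{steer}}
Let $g$ be a rank two limit as in Lemma \ref{rank2}. Replacing it by $h^m\ga g\ga'h^m$ for suitable $\ga,\ga'\in\Ga$ and $m$, we may assume that its adjugate $\adj g$ is $(3,\kappa/2)$-dominant. Then $\ker g$ is spanned by a vector of $\sC_3$, so $g$ is injective on every plane in $\mathcal L$. Choose $s_1,s_2,s_3\in\Ga$ such that the kernels of the $gs_i$ span $\br^3$. There is $c>0$ such that for every flag, some $gs_i$ is injective on its plane and has derivative at least $c$ there.

Let $\xi$ be a flag with plane in $\mathcal L$. By Lemma \ref{expand} applied to $g\xi$, some rank two matrix $g_1=gs_i\ga g$ has $J_{g_1}(\xi)>4$. It has the same kernel and image as $g$, so $\adj g_1$ is proportional to $\adj g$. An element $w\in\Ga$ which is projectively close to $g_1$ therefore lies in $\sS_3$ and has $J_w(\xi)>4$. By compactness, $w$ can be chosen from a finite set $\mathcal W$ independent of $\xi$.

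Apply this to the flag formed by the image of $\iota$ and its major axis. We get
$$\dis(w\iota)\le\tfrac14\dis\iota+C,$$
where $C$ depends only on $\mathcal W$. So the distortion can be halved as long as it exceeds $4C$, and the image remains in $\mathcal L$. Repeating this $O(\log\dis\iota)$ times proves the proposition.\qed

\section{Dimension of stationary measures}
For $p\in\sC_3$ and $y\in\sC_1$, let $\pi_p(y)$ be the number $q$ such that $y\in\br(e_1+qe_2)+\br p$. This is the radial projection from $p$. For unit vectors, we have
$$|\pi_p(y)-\pi_p(y')|\asymp|\det(p,y,y')|.$$

\begin{prop}\label{dim}
The measure $\nu$ is exact dimensional with
$$\dim\nu\ge\tfrac12(\delta+1)-O(\e),$$
and $\pi_p\nu$ is absolutely continuous for $\nu^-$-almost every $p$.
\end{prop}

We will use the following two results.

\begin{thm}[{\cite[\S1.2.2]{LPX}, \cite{Ra}, \cite{LL}}]\label{LPX}
Consider a finitely supported random walk generating a Zariski dense discrete subgroup of $G$, with asymptotic entropy $h_{\rm RW}$ and with gap $\chi$ between its first two Lyapunov exponents. Let $\nu$ and $\nu^-$ be the stationary measures on $\mathbb P^2$ of the walk and of its inverse. Then $\nu$ is exact dimensional, and for $\nu^-$-almost every $p$, the radial projection of $\nu$ from $p$ is exact dimensional of dimension $\min(1,h_{\rm RW}/\chi)$.
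\end{thm}

\begin{thm}[\cite{Or}]\label{Orp}
If a compactly supported measure on $\br^2$ has finite $t$-energy for some $t>1$, then its radial projection from $p$ is absolutely continuous for all $p$ outside its support, apart from a set of Hausdorff dimension at most $2-t$.
\end{thm}

The formula for $\dim\nu$ in \cite{LPX} involves the Furstenberg entropy of $\nu$, which may be smaller than $\log\#\A$. We use instead an $L^2$ argument in the manner of C\'ordoba \cite{Co}, in which \eqref{count} controls the overlaps.

\subsection*{Proof of Proposition \ref{dim}}
Let $s=\dim\nu$ and $s^-=\dim\nu^-$. We have $h_{\rm RW}=\log\#\A>\chi$ by Lemma \ref{alph} and \eqref{gaps}, so the projections in Theorem \ref{LPX} have dimension one. By Egorov's theorem, there are sets $K$ and $L$ with $\nu(K)>3/4$ and $\nu^-\otimes\nu(L)>3/4$ such that, for all $0<r<1$:
\begin{itemize}
\item $K$ is covered by $O(r^{-s-\e})$ balls of diameter $r$;
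\item the first projection of $L$ meets any $r$-ball in $\nu^-$-measure $O(r^{s^--\e})$;
\item $\nu\{y:(p,y)\in L,\ \pi_p(y)\in I\}\ll r^{1-\e}$ for every $p$ and every interval $I$ of length $r$.
\end{itemize}

Let $R=Q^k$ be large. Choose independently $p_0$ with law $\nu^-$, a uniform word $a$ of length $k$, and $y$ with law $\nu$. Then $x=ay$ has law $\nu$, and $(p,y)=(a^{-1}p_0,y)$ has law $\nu^-\otimes\nu$. In this proof, points are represented by unit vectors. The event $\{x\in K,\ (p,y)\in L\}$ has probability at least $1/2$. Take an independent copy, marked with primes. Let $\mathcal E$ be the event that this holds for both copies and $d(x,x')\le R^{-2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{lower}
\operatorname{Prob}(\mathcal E)\ges R^{-2s}.
\end{equation}

On $\mathcal E$, we have $\|a^{-1}x\|\les R^{-1}$ and $\|a'^{-1}x\|\les R^{-1}$. Put $\tau=a'^{-1}a$. Since $\|ap\|\les R^{-1}$, Lemma \ref{tri} gives
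$$N(\tau)\les R\quad\text{and}\quad d(p,p(\tau))\les N(\tau)^{-1}.$$
Moreover $\|\tau p\|\les1$ and $\|\tau y\|\les1$. By \eqref{low}, both $p$ and $y$ are at distance $\les N(\tau)^{-1}$ from the line $p(\tau^{-t})^\perp$. Given $\tau$ and $p$, this confines $\pi_p(y)$ to an interval of length $\les N(\tau)^{-1}$. So for a fixed $\tau\in\Ga$, the probability that $(p,y)$ lies in $L$ and meets these conditions is $\les N(\tau)^{-s^--1}$.

Given $\tau$ and the first copy, the word $a'=a\tau^{-1}$ occurs with probability $\les R^{-\delta}$. Now fix $p_0'$ as well. If $a'y_1'$ and $a'y_2'$ are both within $R^{-2}$ of $x$, then
$$\|a'^{-1}p_0'\|\,|\det(p',y_1',y_2')|=|\det(p_0',a'y_1',a'y_2')|\les1 .$$
This confines $\pi_{p'}(y')$ to an interval of length $\les R^{-1}$. Summing over $\tau$ and using \eqref{count}, we get
$$\operatorname{Prob}(\mathcal E)\les R^{-\delta-1}\sum_{N(\tau)\les R}N(\tau)^{-s^--1}\les\max(R^{-\delta-1},R^{-2-s^-}).$$
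With \eqref{lower}, this gives $2s\ge\min(\delta+1,2+s^-)-O(\e)$. The same argument for $\A^{-1}$ gives this inequality with $s$ and $s^-$ exchanged. As $\delta\le3$, we conclude that $\min(s,s^-)\ge(\delta+1)/2-O(\e)$.

In particular $s,s^->1$. So $\nu$ is a countable sum of measures of finite $t$-energy for some $t>1$, and $\nu^-$ vanishes on sets of dimension less than $1$. The supports of $\nu$ and $\nu^-$ are disjoint and lie in one affine chart, so Theorem \ref{Orp} gives the last assertion.\qed

\section{Existence of folded pairs}
For $u\in\Ga$ and $r>0$, define a function and a measure on $\Om\times\Om$ by
$$F_u(\om',\om)=\frac{\langle f(\om'),u\,x(\om)\rangle}{\|u\|},\qquad\m_{u,r}=\frac1r\,(\sP\otimes\sP)|_{\{|F_u|\le r\}}.$$
We say that a measure $\m$ on $\Om\times\Om$ is \emph{$c$-robust} if
$$\m(E'\times E)\ge c\quad\text{whenever}\quad\sP(E),\sP(E')\ge1-c .$$
We say that $u$ is \emph{$\beta$-balanced} if $u\in\Ga\cap\sS_3$ and $\theta(u)\ge\beta$. The first proposition creates an overlap at one scale, and the second carries it to a finer scale.

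\begin{prop}\label{start}
There exist $\beta,c,C>0$ such that for every small $r>0$, there is a $\beta$-balanced element $u$ with $\|u\|\le r^{-C}$ for which $\m_{u,r}$ is $c$-robust.
\end{prop}
\begin{proof}
By Proposition \ref{dim}, we can fix $\eta\in\Om$ such that for the unit vector $p=x^-(\eta)$, the measure $\pi_p\nu$ has a density $D$. Let $q$ be a Lebesgue point of $D$ with $D(q)>0$. For a small constant $l>0$ to be chosen below, put
$$\iota(t_1,t_2)=t_1(e_1+qe_2)+t_2\,le_2 .$$
Let $b=\eta_m\cdots\eta_1$, with $m$ large. Proposition \ref{steer} for $b\iota$ gives $v=wb\in\Ga\cap\sS_3$ with $\dis(v\iota)\le C_0$ and $\log\|v\|\ll m$. The transposed construction gives $p',D',q',\iota'$ and $v'\in\Ga^t\cap\sS_3$. Set
$$u=v'^tv\in\Ga\cap\sS_3\quad\text{and}\quad\Phi=\iota'^tu\iota=(v'\iota')^t(v\iota).$$
Any two planes in $\mathcal L$ make a small angle, so $\dis\Phi\le2C_0^2$. This bound does not depend on $l$.

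Both $p$ and $u^{-1}e_3$ lie in $b^{-1}\sC_3$, which has diameter $O(Q^{-m/2})$, and $\|u^{-1}e_3\|\gg Q^{m/2}$. The same applies to $u^t$, so
$$\|up\|+\|u^tp'\|\ll Q^{-m/2}\|u\| .$$
It follows that $\|\Phi\|\gg_l\|u\|$ for large $m$. Hence $u$ is $\beta$-balanced for some $\beta=\beta(l)>0$. Define
$$t=\frac{\pi_p(x(\om))-q}{l},\quad t'=\frac{\pi_{p'}(f(\om'))-q'}{l},\quad\phi(t',t)=\frac{\langle(1,t'),\Phi(1,t)\rangle}{\|\Phi\|}.$$
Then $|F_u|\le16|\phi(t',t)|+O(Q^{-m/2})$. We choose $m\asymp\log(1/r)$ so that the error is at most $r/2$; this gives $\|u\|\le r^{-C}$.

The zero set of $\phi$ is the graph of a M\"obius transformation which lies in a compact set depending only on $C_0$. Thickening an arc of this graph, we find $T=T(C_0)$ and a subset $Z\subset[-T,T]^2$ on which $|\phi|\le r/32$, whose area is at least $r/T$, and whose horizontal and vertical sections have length at most $Tr$.

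Suppose that $\sP(E)\ge1-c$. The image of $\sP|_E$ under $t$ has a density $lD_E$, where
$$\int_{-T}^T|D_E(t)-D(q)|\,dt\le\int_{-T}^T|D(q+lt)-D(q)|\,dt+\frac cl .$$
Choose $l$, and then $c$, so small that $D_E\ge D(q)/2$ on $[-T,T]$ outside a set of length $1/(4T^2)$, and likewise for $E'$. These two exceptional sets remove at most half of the area $r/T$ from $Z$. Therefore
$$\m_{u,r}(E'\times E)\ge l^2D(q)D'(q')/(8T),$$
and it remains to decrease $c$ below this number.
\end{proof}

\begin{prop}\label{step}
For every $\beta>0$, there is $M\ge1$ such that the following holds for every $c>0$ and all $k$ large in terms of $\beta$ and $c$. Let $R=Q^k$ and
$$R^{-3/2}\le r'\le r\le R^{-1-4\e}.$$
Let $u$ be $\beta$-balanced, and let $\mathcal P\subset\Om\times\Om$ be a union of products of $k$-cylinders. If $\m_{u,r}|_{\mathcal P}$ is $c$-robust, then $\m_{u,r'}|_{\mathcal P}$ is $(c/M)$-robust.
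\end{prop}
\begin{proof}
The image of a $k$-cylinder in $\mathbb P^2$ is a thin needle, along which the measure is almost uniform at the scale $r$ near most points. We will show that $F_u$ is almost linear on a product of two needles.

\emph{Coordinates.} Take $p_0$ in the support of $\nu^-$, to be specified below. Let $Z$ be the cylinder of a word $b$ of length $k$, and put $p=b^{-1}p_0$. For $\om\in Z$, we have $x(\om)=by$ in $\mathbb P^2$, where $y$ has conditional law $\nu$. Let $q=\pi_p(y)$. The multiple of $b(e_1+qe_2)$ with first coordinate $1$ can be written as $x_Z+te_Z$, where $x_Z=be_1/b_{11}$ and $e_Z\perp e_1$ is a unit vector depending only on $Z$. This defines $t=t(\om)$. Since $b$ contracts $p$ by a factor $\asymp\sigma_3(b)$, \eqref{gaps} gives
\begin{equation}\label{coord}
x(\om)=x_Z+t(\om)e_Z+O(R^{-2+2\e})\quad\text{and}\quad|t(\om)|\ll R^{-1+3\e}.
\end{equation}
On $[-1,1]$, the map $q\mapsto t$ is a M\"obius transformation whose derivative has size $\asymp\theta(b)\ge R^{-1-3\e}$ and has uniformly Lipschitz logarithm.

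\emph{Good points.} Let $T$ be a large constant depending only on $\beta$, and let $\zeta=1/(48T^2)$. For $\om\in Z$, let $I_\om$ be the interval of radius $Tr$ around $t(\om)$. In the coordinate $q$, it has length $O(TR^{-\e})$. If $p_0$ is chosen with law $\nu^-$, independently of $\om$, then $(p,y)$ has law $\nu^-\otimes\nu$, whatever $k$ is. By Proposition \ref{dim}, the Lebesgue differentiation theorem and Fubini's theorem, we can thus choose $p_0$ so that the image of each $\sP|_Z$ under $t$ has a density $D$, and
\begin{equation}\label{good1}
\int_{I_\om}|D-D(t(\om))|<\zeta D(t(\om))|I_\om|
\end{equation}
for all $\om$ outside a set whose measure is $o(1)$ as $k\to\infty$.

Given $E\subset\Om$, let $D_E\le D$ be the density of the image of $\sP|_{Z\cap E}$. Let $\tilde E$ be the set of $\om$ which satisfy \eqref{good1} and
\begin{equation}\label{good2}
\int_{I_\om}(D-D_E)\le\zeta\int_{I_\om}D .
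\end{equation}
In each cylinder, the values of $t$ at which \eqref{good2} fails can be covered by such intervals with multiplicity at most two. Hence
\begin{equation}\label{tilde}
\sP(\Om-\tilde E)\le2\zeta^{-1}\sP(\Om-E)+o(1).
\end{equation}
For $\om\in\tilde E$, we have $D_E\ge D(t(\om))/2$ on $I_\om$ outside a set of length $6\zeta|I_\om|=r/(4T)$. For a second set $E'$, the transposed construction gives $f_{Z'},e'_{Z'},t',D',I'_{\om'}$ and $\tilde E'$.

\emph{Linearization.} Let $Z'\times Z$ be a product of $k$-cylinders which meets $\{|F_u|\le r\}$. By \eqref{coord}, on this product and for large $k$,
\begin{equation}\label{lin}
|F_u-(A+Bt+B't')|\ll R^{-2+6\e}=o(r'),
\end{equation}
where
$$\begin{pmatrix}A&B\\B'&C\end{pmatrix}=\frac1{\|u\|}\begin{pmatrix}\langle f_{Z'},ux_Z\rangle&\langle f_{Z'},ue_Z\rangle\\\langle e'_{Z'},ux_Z\rangle&\langle e'_{Z'},ue_Z\rangle\end{pmatrix}.$$
The entries are at most $2$ in absolute value, and $A=o(1)$. The vectors $n=x_Z\wedge e_Z$ and $n'=f_{Z'}\wedge e'_{Z'}$ lie in $\sC_3$ and have norm $\asymp1$. Since $u\in\sS_3$,
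$$|AC-BB'|=|\langle n',u^{-t}n\rangle|/\|u\|^2\asymp\theta(u)\ge\beta .$$
Thus $|B|,|B'|\gg\beta$, and we may choose $T$ so that $|B|,|B'|\ge5/T$.

\emph{Comparison of the two scales.} Let $(\om',\om)\in(Z'\cap\tilde E')\times(Z\cap\tilde E)$ satisfy $|F_u|\le r$. Let $W$ be the part of $Z'\times Z$ on which $(t',t)$ lies in the square $I'_{\om'}\times I_\om$. At the center of the square, $|A+Bt+B't'|\le2r$. So the strip $\{|A+Bt+B't'|\le r'/2\}$ meets the square in area at least $rr'$. Its horizontal and vertical sections have length at most $Tr'$, so an area of at least $rr'/2$ remains after removing the two exceptional sets. By \eqref{lin} and \eqref{good1},
$$\m_{u,r'}(W\cap(E'\times E))\ge\frac r8D(t(\om))D'(t'(\om'))\ge\frac{\sP\otimes\sP(W)}{128T^2r}\ge\frac{\m_{u,r}(W)}{128T^2}.$$
The centers of these squares are covered by a subfamily of bounded multiplicity. Summing over this subfamily, and then over $Z'\times Z\subset\mathcal P$, we get
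$$\m_{u,r'}(\mathcal P\cap(E'\times E))\gg T^{-2}\,\m_{u,r}(\mathcal P\cap(\tilde E'\times\tilde E)).$$
In view of \eqref{tilde}, the proposition holds with $M$ a large multiple of $T^2$.
\end{proof}

\section{The growth dichotomy}

\subsection*{Proof of Theorem \ref{main}}
Suppose that $\Ga$ is not a lattice and that $\delta>2$. By \eqref{T}, the assumptions \eqref{stand} hold. Let $\beta,c,C$ be given by Proposition \ref{start}, and $M$ by Proposition \ref{step}. For a large integer $k_0$, put
$$k_{j+1}=\lceil(1+4\e)k_j\rceil,\qquad R_j=Q^{k_j},\qquad r_j=R_{j+1}^{-1}.$$
Choose $J$, independent of $k_0$, such that $R=R_J$ satisfies $R^\e\ge\max(R_0,r_0^{-C})$. All estimates below refer to this $R$, as $k_0\to\infty$. Note that $R_{j-1}\approx R_j\approx r_j^{-1}$ for $1\le j\le J$. Let $u$ be the element given by Proposition \ref{start} for $r_0$, so that $\|u^{\pm1}\|\les1$. Write $\m_j=\m_{u,r_j}$.

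We first describe the coincidences among folded products. Let $(\om',\om)$ satisfy $|F_u(\om',\om)|\le r_J$. With $k=k_J$, set
\begin{equation}\label{prod}
a=\om'_k\cdots\om'_1,\qquad b=\om_1\cdots\om_k,\qquad g=aub .
\end{equation}
By \eqref{needle} applied to $b$ and $a^t$, we have $\|g\|\les R^2|F_u|+R\les R$. Since $a,u,b\in\sS_3$, we have $\|g^{-1}\|\approx R^2$. Hence
\begin{equation}\label{size}
N(g)\les R^{3/2}.
\end{equation}

Suppose that $g=a_1ub_1$ for another pair of words of length $k$, and put $\tau=b_1b^{-1}$. By Lemma \ref{alph}(3), $\tau$ determines this pair. The vector $v=p(g)$ satisfies $\|bv\|\le\|(au)^{-1}\|\|gv\|\les R^{-1}$, and likewise $\|b_1v\|\les R^{-1}$. So Lemma \ref{tri} applies to $b$ and $b_1$. By transposition, it also applies to $a^t$ and $a_1^t$, whose quotient is
$$\tau^*:=(u\tau^{-1}u^{-1})^t,\qquad N(\tau^*)\approx N(\tau).$$
Thus there is an absolute constant $C_1$ such that
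\begin{equation}\label{close}
N(\tau)\le R^{1+C_1\e}\quad\text{and}\quad d(x(\om),p(\tau))+d(f(\om'),p(\tau^*))\le\frac{R^{C_1\e}}{N(\tau)}.
\end{equation}
We say that an element $\tau\in\Ga$ is \emph{close} to a point $(\om',\om)\in\Om\times\Om$ if \eqref{close} holds.

Next, we show that few points have many close elements. Put $c_j=c/(2M)^j$. By Proposition \ref{dim} and Egorov's theorem, there is $K\subset\Om$, independent of $k_0$, such that $\sP(K)\ge1-c_J$ and the images of $\sP|_K$ under $x$ and $f$ give mass $O(r^{(\delta+1)/2-O(\e)})$ to every ball of radius $r$.

For $1\le j\le J$, let $\Ga_j=\{\tau\in\Ga:R_{j-1}<N(\tau)\le R_j\}$, where the upper bound is replaced by $R^{1+C_1\e}$ if $j=J$. Let $n_j(\om',\om)$ be the number of $\tau\in\Ga_j$ which are close to some point in the product of $k_j$-cylinders containing $(\om',\om)$. A given $\tau$ is counted only if $x(\om)$ and $f(\om')$ lie in two fixed balls of radius $\les R_j^{-1}$. By \eqref{count},
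$$\int_{K\times K}n_j\,d\m_j\les r_j^{-1}\cdot R_j^{\delta}\cdot R_j^{-(\delta+1)}\les1 .$$
So there is an absolute constant $C_2$ such that
\begin{equation}\label{bad}
\m_j\big((K\times K)\cap\{n_j>R^{C_2\e}\}\big)\to0\quad\text{as }k_0\to\infty .
\end{equation}

Let $\mathcal P_j$ be the set on which $n_i\le R^{C_2\e}$ for all $1\le i\le j$. It is a union of products of $k_j$-cylinders. We claim that $\m_j|_{\mathcal P_j}$ is $c_j$-robust for $0\le j\le J$, once $k_0$ is large. For $j=0$, this is the choice of $u$. If it holds for some $j<J$, then $\m_{j+1}|_{\mathcal P_j}$ is $2c_{j+1}$-robust by Proposition \ref{step}. Given $E$ and $E'$ of measure at least $1-c_{j+1}$, apply this to $E\cap K$ and $E'\cap K$. By \eqref{bad},
$$\m_{j+1}(\mathcal P_{j+1}\cap(E'\times E))\ge2c_{j+1}-o(1)\ge c_{j+1},$$
which proves the claim.

In particular, the set $\mathcal P_J\cap\{|F_u|\le r_J\}$ has measure at least $c_Jr_J\ges R^{-1}$. By Lemma \ref{alph}(2), it gives rise through \eqref{prod} to $\ges R^{2\delta-1}$ distinct pairs $(a,b)$. Each point of $\mathcal P_J$ has $\les1$ close elements, since those with $N(\tau)\le R_0\le R^\e$ number $\les1$ by \eqref{count}. Hence the products $aub$ take $\ges R^{2\delta-1}$ distinct values. By \eqref{size} and \eqref{count},
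$$R^{2\delta-1}\les R^{3\delta/2}.$$
Thus $\delta\le2+O(\e)$. The implied constant is absolute, so this contradicts $\delta>2$ when $\e$ is small.\qed

\subsection*{Proof of Theorem \ref{dich}}
In each item, the two alternatives exclude each other. A lattice satisfies the first ones, item (5) following from Poincar\'e recurrence. If $\Ga$ is not a lattice, then $\psi_\Ga\le\rho$ by Theorem \ref{main}. This inequality implies that $L^2(\Ga\backslash G)$ is tempered \cite{LWW} and that $\la_0=\|\rho\|^2$ \cite{WZ}.

It remains to show that $\dim_H\La_c\le2$. Let $(x,\ell)\in\La_c$, with $\|x\|=1$, and let $n$ be a unit normal of $\ell$. There is an integer $C$ such that $\|\ga^{-1}x\|\le C/\|\ga\|$ and $\|\ga^tn\|\le C/\|\ga^{-1}\|$ for infinitely many $\ga\in\Ga$. By \eqref{low}, for fixed $C$ and $\ga$, these conditions confine $x$ and $\ell$ to balls of radii $C\theta(\ga)$ and $C\theta(\ga^{-1})$. Let $r_\ga\le r_\ga'$ be the two numbers $\theta(\ga^{\pm1})$, so that $r_\ga r'_\ga=N(\ga)^{-2}$. Since $x\in\ell$, the corresponding set of flags is covered by $O_C(r_\ga'/r_\ga)$ balls of radius $r_\ga\le N(\ga)^{-1}$. For every $t>0$, as $\delta\le2$,
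$$\sum_{\ga\in\Ga}\frac{r'_\ga}{r_\ga}\,r_\ga^{2+t}\le\sum_{\ga\in\Ga}N(\ga)^{-2-t}<\infty .$$
Hence $\La_c$ has zero $(2+t)$-dimensional Hausdorff measure.\qed

\subsection*{Proof of Corollary \ref{thin}}
Suppose that $L^2(\Ga\backslash G)$ is not tempered, so that $\delta>2$. Lemma \ref{alph} applies to any Zariski dense discrete subgroup. Let $\Ga'<\Ga$ be generated by the resulting set $\A$ and by the given copy of $\z^2$, or the given element. Then $\Ga'$ is finitely generated and Zariski dense. For small $\e$, Lemma \ref{alph} and \eqref{count} for $\Ga'$ show that $\psi_{\Ga'}(1,0,-1)>2$. By \cite[Thm. 1.4]{DH}, a Zariski dense subgroup of $\SL_3(\z)$ containing $\z^2$, or an element of infinite order with a non-real eigenvalue, acts minimally on $\F$. So $\Ga'$ is a lattice by Theorem \ref{main}, and $\Ga$ has finite index in $\SL_3(\z)$.\qed

\end{document}
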